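\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\D}{\mathsf D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}

\title[Gravity-capillary water waves]{Dispersive blow-up for the three-dimensional gravity-capillary water wave system}
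\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that dispersive blow-up occurs for the full three-dimensional water wave system with gravity and surface tension. There are $C^\infty$ data of finite energy, arbitrarily close to rest, with a solution that stays $C^\infty$ until a prescribed time, at which the fluid velocity becomes infinite at a single point. The pressure blows up as well, while the free surface remains a graph of arbitrarily small slope. The same singularity can be produced on top of any smooth axisymmetric solution. The system is quasilinear, so the usual argument based on smoothing of the Duhamel term is not available. Instead we construct converging rings of capillary ripples, prove that they are stable until just before they reach the axis, and superpose infinitely many of them.
\end{abstract}

\maketitle

\section{Introduction and main results}

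\subsection{The model}
Consider an ideal fluid of unit density in irrotational motion in the region $\{(x,z)\in\R^2\times\R: z<\eta(t,x)\}$, subject to gravity $g>0$ and to surface tension, normalized to $1$. Let $\Phi$ be the velocity potential and $\psi$ its trace on the surface. Then $U=(\eta,\psi)$ solves
\begin{equation}\label{WW}
\begin{cases}
\p_t\eta=G(\eta)\psi,\\[1mm]
\p_t\psi=\kappa(\eta)-g\eta-\dfrac12|\nabla\psi|^2+\dfrac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)},
\end{cases}
\end{equation}
which we abbreviate as $\p_tU=\cF(U)$. Here $G(\eta)\psi=(\p_z\Phi-\nabla\eta\cdot\nabla\Phi)|_{z=\eta}$, and
$\kappa(\eta)=\dv\big(\nabla\eta/\sqrt{1+|\nabla\eta|^2}\big)$. The pressure at the surface is $-\kappa(\eta)$, and the velocity there is $v=(V,B)$, with
\begin{equation}\label{VB}
B=\frac{\p_t\eta+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-B\nabla\eta .
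\end{equation}
The conserved energy is $\int\big(\frac12\psi G(\eta)\psi+\frac g2\eta^2+\sqrt{1+|\nabla\eta|^2}-1\big)dx$.

Dispersive blow-up is the formation of a singularity from smooth data by waves of different lengths that reach the same point at the same time. Bona and Saut proved that it occurs for generalized Korteweg-de Vries equations \cite{BS1}. They later proved it for Schr\"odinger equations and for the \emph{linearized} water wave system, and proposed it as a mechanism for rogue waves \cite{BS2}. Further results are in \cite{LSc,LPS}. Linares and Palacios \cite{LP} treated the Schr\"odinger-Korteweg-de Vries system, a model for the interaction of short and long capillary-gravity waves. A typical statement is the following case of a theorem of Bona, Ponce, Saut and Sparber.

\begin{thmA}[\cite{BPSS}]
Let $x_*\in\R^d$ and $t_*>0$. There is $u_0\in C^\infty\cap L^2\cap L^\infty(\R^d)$ for which the cubic Schr\"odinger equation has a solution $u$ on an interval $[0,T]$, $T>t_*$, such that $u$ is continuous for $t\ne t_*$, $u(\cdot,t_*)$ is continuous for $x\neq x_*$, and $|u(x,t)|\to\infty$ as $(x,t)\to(x_*,t_*)$.
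\end{thmA}

The nonlinear results in these papers are obtained by showing that the Duhamel term is more regular than the linear evolution. They leave open the question behind the theory: does the phenomenon occur for the water wave equations themselves? In \eqref{WW} the nonlinear terms carry as many derivatives as the linear ones. Moreover, a solution with unbounded velocity lies far outside the spaces of the local theory \cite{ABZ,PN}.

Let us recall the closest results for \eqref{WW}. Data that are small in high order weighted Sobolev spaces give global smooth solutions \cite{DIPP}. In splash singularities \cite{CCFGG,CS} the surface touches itself, while velocity and curvature stay bounded. Zhu \cite{Z} related singularities at one time to oscillations at infinity at another, for solutions in the class of the local theory; these too have bounded velocity and curvature. Recently Carballeira, Castro-L\'opez, Garc\'ia-Ju\'arez, G\'omez-Serrano and Pasquariello \cite{CCGGP} constructed two-dimensional self-similar capillary waves that form a corner. Their interfaces converge to an infinite wedge, so they are not finite energy perturbations of a flat surface.

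\subsection{Main results}
We call a solution \emph{regular} if it belongs to $C^\infty([0,T];H^\infty\times H^\infty)$, and \emph{axisymmetric} if $\eta$ and $\psi$ are radial in $x$. Our main result answers the question above.

\begin{thm}\label{MT}
Let $T,\delta>0$, and let $\bar U$ be a regular axisymmetric solution of \eqref{WW} on $[0,T]$, for instance $\bar U=0$. There is an axisymmetric solution
\[
U\in C^\infty([0,T)\times\R^2)\cap C([0,T];H^2\times H^{3/2})
\]
of \eqref{WW}, with finite and constant energy, which has the following properties.
\begin{enumerate}
\item The quantity $\|\eta-\bar\eta\|_{C^{5/2}}+\|\psi-\bar\psi\|_{C^2}+\|v-\bar v\|_{C^1}$ is at most $\delta$ at $t=0$, and is bounded on $[0,T']$ for every $T'<T$.
\item The velocity $v$ is continuous on $[0,T]\times\R^2\setminus\{(T,0)\}$, and for all $t\in[0,T]$
\[
\|U-\bar U\|_{H^2\times H^{3/2}}+\|\eta-\bar\eta\|_{C^1}+\big\||x|^{1/2}(v-\bar v)\big\|_{L^\infty}\le\delta .
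\]
\item For every $R>0$,
\[
\lim_{t\uparrow T}\ \sup_{|x|\le R}|v(t,x)|=\lim_{t\uparrow T}\ \sup_{|x|\le R}|\kappa(\eta)(t,x)|=+\infty .
\]
Moreover, in every neighborhood of the origin, $v(T)\notin L^p$ for all $p>4$ and $\eta(T)\notin C^{1,\beta}$ for all $\beta>0$.
\end{enumerate}
\end{thm}

Lipschitz surfaces and velocities of size $|x|^{-1/2}$ are invariant under the scaling of capillary waves. So the singularity in (3) comes arbitrarily close to the critical strength. To our knowledge, this is the first example of blow-up of the velocity for \eqref{WW} from smooth finite energy data near the state of rest.

Theorem \ref{MT} follows by iterating a statement about regular solutions.

\begin{thm}\label{FT}
Let $\bar U$ be a regular axisymmetric solution on $[0,T]$, and let $0<\delta<\min(T,1/2)$. There is a regular axisymmetric solution $U$ on $[0,T]$ such that:
\begin{enumerate}
\item[(a)] the inequality in Theorem \ref{MT}(2) holds for all $t\in[0,T]$;
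\item[(b)] the quantity in Theorem \ref{MT}(1) is at most $\delta$ on $[0,T-\delta]$, and the space-time derivatives of $U-\bar U$ of order at most $1/\delta$ are bounded by $\delta$ on $[0,T-\delta]\times\{|x|\le1/\delta\}$;
\item[(c)] there is $\varrho\in(0,\delta)$ such that the mean values of $|\nabla\eta(T)|$ and $|\nabla\psi(T)|$ on the disc $\{|x|\le\varrho\}$ are larger than $\varrho^{\delta}$ and $\varrho^{-1/2+\delta}$, respectively.
\end{enumerate}
\end{thm}

The solution in Theorem \ref{FT} is $\bar U$ plus a ring of ripples of wavelength about $1/N$. The ring starts at distance about $N^{1/2}$ from the axis and would focus just after time $T$. Its amplitude grows like the inverse of its radius. Therefore $\int_0^T\|\nabla v\|_{L^\infty}dt$ stays bounded as $N\to\infty$, although the final velocity is almost $N^{1/2}$. This is what makes the ring stable, and it is where the dimension is used. The other main point is that the nonlinear terms can be written in a form in which the mean flow driven by the ripples is weaker than expected; see \eqref{Qform}.

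The scheme of an approximate solution of high order followed by a stability estimate is that of nonlinear geometric optics; see \cite{G}, and \cite{JMR} for focusing at a point. Energy estimates by time derivatives for capillary waves appear in \cite{RT}. The conservation forms that we use go back to \cite{BO}.

\begin{remark}
As in Theorem A, the data in Theorem \ref{MT} oscillate rapidly at infinity. They do not belong to $H^\infty$, and we make no claim about blow-up from $H^\infty$ data. The singular solution is obtained as a limit of regular solutions. We do not study its uniqueness or its continuation past $T$.
\end{remark}

\subsection{Notation}
The operators $\nabla$, $\dv$, $\Delta$ and $|D|=(-\Delta)^{1/2}$ act in $x$ unless we write a subscript, and $r=|x|$. We set $X^l=H^{l+1}\times H^{l+1/2}$ and $X=X^0$. For $\D=\p_t^m\p_x^\alpha$ we put $|\D|=\frac32m+|\alpha|$.

The letter $N$ denotes a large parameter. Implicit constants do not depend on $N$ or $t$. We write $a\lessapprox b$ if $a\lesssim_\sigma N^\sigma b$ for every $\sigma>0$. For functions on $\R^2$ or on $\R^3_-=\{z<0\}$, at a fixed time,
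\[
\|f\|_l=\|(1-N^{-2}\Delta)^{l/2}f\|_{L^2},\qquad
[f]_l=\sum_{0\le 3m/2\le l}N^{-3m/2}\|\p_t^mf\|_{l-3m/2}.
\]
For pairs, $[W]_{X,l}=[(1-\Delta)^{1/2}W_1]_l+[(1-\Delta)^{1/4}W_2]_l$. We write $f\in\cO(M)$ if $\|\D f\|_{L^2}\lesssim_{\D}N^{|\D|-M}$ for every $\D$.

\subsection{Organization of this paper}
Section 2 contains elliptic estimates and the linearized system. In Section 3 we build an approximate solution, whose value at $t=0$ provides the initial data. Section 4 proves its stability and Theorem \ref{FT}. Theorem \ref{MT} is deduced in Section 5.

\section{Preliminaries}

\subsection{Local theory}
We use the following known result.

\begin{thm}[\cite{ABZ,PN}]\label{LWP}
Let $l>5/2$ and $U_0\in X^l$. Then \eqref{WW} has a unique maximal solution $U\in C([0,T^*);X^l)$ with $U(0)=U_0$. If $T^*<\infty$, then $\|U(t)\|_{X^l}$ is unbounded on $[0,T^*)$. If $U_0\in H^\infty\times H^\infty$, then $U$ is regular on compact subintervals of $[0,T^*)$.
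\end{thm}

By uniqueness, radial data give axisymmetric solutions.

\subsection{Elliptic estimates}
The \emph{flattened potential} $\phi(x,z)=\Phi(x,z+\eta(x))$ satisfies, in $\R^3_-$,
\[
\dv_{x,z}(A\nabla_{x,z}\phi)=0,\qquad
A=A(\nabla\eta)=\begin{pmatrix}I&-\nabla\eta\\-\nabla\eta^T&1+|\nabla\eta|^2\end{pmatrix}.
\]
We have $G(\eta)\psi=e_3\cdot A\nabla_{x,z}\phi|_{z=0}$.

\begin{lem}\label{ell}
Let $l\ge0$, and assume $|\p_x^\alpha\nabla\eta|\lesssim N^{|\alpha|}$ for $|\alpha|\le\lceil l\rceil$. Suppose that $\mathbf w=A\nabla_{x,z}u+\mathbf f$ is divergence free, that $\nabla_{x,z}u\in L^2$, and that $u|_{z=0}=u_0$. Then
\[
\|\nabla_{x,z}u\|_l+N^{-1/2}\big\|w_3|_{z=0}\big\|_{l-1/2}\lesssim\|\mathbf f\|_l+\||D|^{1/2}u_0\|_l .
\]
If $|\D\nabla\eta|\lesssim N^{|\D|}$ for all $\D$, the same holds with the norms $[\,\cdot\,]$.
\end{lem}

\begin{proof}
After subtracting $e^{z|D|}u_0$, the bound for $u$ with $l=0$ is the Lax-Milgram estimate. For integer $l$, commute with $N^{-1}\p_x$; for other $l$, interpolate. Since $\p_zw_3=-\dv\mathbf w_x$, the Fourier transform in $x$ satisfies
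$|\widehat w_3(\zeta,0)|^2\le2|\zeta|\int|\widehat{\mathbf w}(\zeta,z)|^2dz$. This gives the trace bound. For the last assertion, commute with $N^{-3/2}\p_t$ as well.
\end{proof}

With $N=1$ these are the usual Sobolev estimates for a fixed smooth surface.

\subsection{The linearized system}
Let $U$ be a regular solution. The shape derivative formula \cite{L} states that
\[
\cF_1'(U)W=G(\eta)(W_2-BW_1)-\dv(VW_1).
\]
Differentiating the second equation gives
\[
\cF_2'(U)W=\dv(\mathbb A\nabla W_1)-gW_1-V\cdot\nabla W_2+BV\cdot\nabla W_1+B\,\cF_1'(U)W,
\]
where $\mathbb A=\mathbb A(\nabla\eta)$ is the Hessian of $\sqrt{1+|\cdot|^2}$. Put $n=W_1$, $\varphi=W_2-BW_1$ and $\fa=g+\p_tB+V\cdot\nabla B$. Then $\p_tW=\cF'(U)W+R$ is equivalent to
\begin{equation}\label{lin}
\cL_U\begin{pmatrix}n\\ \varphi\end{pmatrix}:=
\begin{pmatrix}\p_tn+\dv(Vn)-G(\eta)\varphi\\
\p_t\varphi+V\cdot\nabla\varphi+\fa n-\dv(\mathbb A\nabla n)\end{pmatrix}
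=\begin{pmatrix}R_1\\R_2-BR_1\end{pmatrix}.
\end{equation}

\begin{lem}\label{energy}
Let $\cL_U(n,\varphi)=(F_1,F_2)$ and $e=\int\mathbb A\nabla n\cdot\nabla n+\int\varphi\,G(\eta)\varphi$. With constants depending only on $\|\nabla\eta\|_{L^\infty}$, we have $e\sim\|\nabla n\|_{L^2}^2+\||D|^{1/2}\varphi\|_{L^2}^2$ and
\[
|e'|\lesssim\|\nabla v\|_{L^\infty}e+e^{1/2}\big(\|\nabla^2V\|_{L^\infty}\|n\|_{L^2}+\|F_1\|_{H^1}+\|F_2-\fa n\|_{H^{1/2}}\big).
\]
\end{lem}

\begin{proof}
The equivalence follows from the Dirichlet principle. Let $D_t=\p_t+V\cdot\nabla$, and let $\Psi$ be the harmonic extension of $\varphi$. The fluid domain is transported by the divergence free field $\nabla_{x,z}\Phi$, so
\[
\frac d{dt}\int\varphi\,G(\eta)\varphi=2\int D_t\varphi\;G(\eta)\varphi-2\int_{z<\eta}\nabla^2_{x,z}\Phi\,(\nabla_{x,z}\Psi,\nabla_{x,z}\Psi).
\]
The matrix $\nabla^2_{x,z}\Phi$ is harmonic, symmetric and trace free. Its boundary values are therefore determined algebraically by $\nabla v$ and $\nabla\eta$, and by the maximum principle it is $O(\|\nabla v\|_{L^\infty})$.

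For the first term of $e$ we use $D_t\nabla\eta=\nabla B-(\nabla V)\nabla\eta$ and
\[
D_t\nabla n=\nabla(G(\eta)\varphi+F_1)-(\nabla V)\nabla n-\nabla(n\dv V).
\]
The terms $2\int\mathbb A\nabla n\cdot\nabla G(\eta)\varphi$ and $2\int\dv(\mathbb A\nabla n)G(\eta)\varphi$ cancel. The remaining terms are bounded as stated.
\end{proof}

\begin{lem}\label{back}
Let $\bar U$ be a fixed regular solution on $[0,T]$, and let $l\ge0$. The operator $\cF'(\bar U)$ and its time derivatives map $X^{l+3/2}$ to $X^l$, and
\begin{equation}\label{ellF}
\|W\|_{X^{l+3/2}}\lesssim\|\cF'(\bar U)W\|_{X^l}+\|W\|_{X^{l+1}}.
\end{equation}
The problem $\p_tW=\cF'(\bar U)W+R$, $W(0)=0$, has a unique solution, and $\|W(t)\|_{X^l}\lesssim\int_0^t\|R\|_{X^l}$. The same holds for $\cL_{\bar U}W=R$.
\end{lem}

\begin{proof}
The first assertions follow from the formulas for $\cF'$, because $G(\bar\eta)$ and $\dv(\bar{\mathbb A}\nabla\cdot)$ are elliptic of orders $1$ and $2$. Adding $\|n\|^2_{H^{-1/2}}+\|\varphi\|_{H^{-1}}^2$ to $e$, Lemma \ref{energy} bounds the propagator in $X$. Applying this bound to $\p_t^mW$ and using \eqref{ellF} bounds it in $X^{3m/2}$. Interpolation gives every $l\ge0$. Existence follows from these a priori estimates in the standard way; compare \cite{ABZ,RT}.
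\end{proof}

\section{Construction of the initial data}

Fix a regular axisymmetric solution $\bar U$ and a number $\gamma\in(0,1/10)$. Write $\cL=\cL_{\bar U}$, $\bar G=G(\bar\eta)$, $j=\sqrt{1+\bar\eta_r^2}$ and $\bar V=\cV x/r$. Set
\[
\tau=N^{-3/2+\gamma},\qquad \rho=T+\tau-t,\qquad \lambda=1+\frac1{N^{1/2}\rho},\qquad \epsilon=\frac{N^{-3/2-\gamma}}{\rho}.
\]
Thus $\rho$ is the time left before the ring focuses, $1/\lambda$ is the length scale of its envelope, and $\epsilon$ is its slope. On $[0,T]$,
\begin{equation}\label{num}
\lambda\lesssim N^{1-\gamma},\quad \epsilon\le N^{-2\gamma},\quad \lambda^{3/2}\lesssim\frac1\rho\le N^{1/2}\lambda,\quad N^{-1/2}\lambda^2\lesssim \frac{N^{-\gamma}}{\rho}.
\end{equation}

\subsection{The phase}
A \emph{symbol} is a function $a$, depending on $N$, such that $|\p_t^m\p_x^\alpha a|\lesssim\rho^{-m}\lambda^{|\alpha|}$ for all $m$ and $\alpha$.

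\begin{lem}\label{phase}
For large $N$ there are a region $\Sigma\subset[0,T]\times\R^2$, on which $r\sim N^{1/2}\rho$, and radial functions $\Theta,\nu$ on $\Sigma$ with the following properties. Put
\[
\xi=\Theta_r,\qquad\varpi=\Theta_t+\cV\Theta_r,\qquad c=\cV-\tfrac32\varpi/\xi,\qquad\cX=\p_t+c\,\p_r .
\]
\begin{enumerate}
\item We have $\varpi=(\xi/j)^{3/2}$ and $\cX\nu=0$. The region $\Sigma$ is the union of the rays $\nu=\mathrm{const}\in[1/2,2]$, each of which runs from $t=0$ to $t=T$.
\item The functions $\nu$, $\xi/N$ and $N^{1/2}\rho\,\nu_r$ are symbols bounded below by a positive constant.
\item Let $h$ be a radial symbol, and let $\cX a=f$ with $a(T)=0$. If $f=h/\rho$, then $a/\log N$ is a symbol. If $f$ is $h$, $N^{1/2}h\,\bar\eta_{rr}$ or $N^{1/2}h\,\bar\eta_r/r$, then $a/\sqrt{\log N}$ is a symbol.
\end{enumerate}
\end{lem}

\begin{proof}
Extend $\bar\eta$ and $\bar V$ smoothly to $t\in\R$. For $\omega\in[1/4,4]$, define $\cK(t,r,\omega)=j\omega^{2/3}+O(N^{-1/2})$ by
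\[
\omega+N^{-1/2}\cV\cK=(\cK/j)^{3/2}.
\]
All derivatives of $\cK$ are bounded, and $\cK_\omega\sim-\cK_{\omega\omega}\sim1$. The derivatives of $\cK$ that contain $\p_t$ tend to zero as $r\to\infty$, uniformly in $N$.

The equation for $\Theta$ reads $\Theta_r=N\cK(t,r,N^{-3/2}\Theta_t)$. We use $r$ as the evolution variable and consider the characteristics
\[
\frac{dt}{dr}=-N^{-1/2}\cK_\omega,\qquad\frac{d\omega}{dr}=N^{-1/2}\cK_t,\qquad (t,\omega)|_{r=0}=(T+\tau,\nu).
\]
Along them $\rho\sim N^{-1/2}r$, so only $r\lesssim N^{1/2}$ is needed. In that range, $N^{-1/2}\int|\cK_t|\,dr=o(1)$, and likewise for the derivatives of $\cK_t$. The variational equations then give
\[
\omega=\nu+o(1),\quad\p_\nu\omega=1+o(1),\quad\p_\nu t\sim\rho,\quad|\p_\nu^m\omega|\lesssim1,\quad|\p_\nu^mt|\lesssim\rho\quad(m\ge1).
\]
Hence $(r,\nu)$ are coordinates on the region covered by the rays. The action integral from the common starting point defines $\Theta$. The speed of the rays is $dr/dt=c\sim-N^{1/2}$. This proves (1).

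At fixed $r$ we have $\p_t=(\p_\nu t)^{-1}\p_\nu$, and $\lambda\sim1+1/r$ on $\Sigma$. So a radial function is a symbol exactly when $|\p_r^l\p_\nu^ma|\lesssim\lambda^l$ in the coordinates $(r,\nu)$. Since $\xi=N\cK$ and $\nu_r=-\nu_t/c$, we obtain (2).

In the same coordinates, $a=\int_{r_T(\nu)}^rf/c\,dr'$, where $r_T(\nu)$ is the radius at time $T$. The function $r_T$ and its derivatives are $O(N^{1/2}\tau)$, and $\lambda\sim1/r_T$ at $r=r_T$. Hence differentiating the lower limit produces only bounded terms. For (3) it remains to note that $\int dr/r\lesssim\log N$ and $\int N^{-1/2}dr\lesssim1$ along a ray, and that
\[
\int_0^{CN^{1/2}}\sup_t|\p_t^m\nabla^2\bar\eta|\,dr\lesssim\sqrt{\log N}.
\]
The last bound is the Cauchy-Schwarz inequality, since the integrand is bounded and lies in $L^2(r\,dr)$.
\end{proof}

\subsection{Oscillating functions}
Let $\cS$ be the class of functions supported in $\Sigma\cap\{3/4\le\nu\le3/2\}$ such that
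\[
|\p_t^m\p_x^\alpha a|\lessapprox\epsilon\rho^{-m}\lambda^{|\alpha|}\quad\text{for all }m,\alpha .
\]
Let $\cS_0$ be the class of functions on $[0,T]\times\R^2$ such that
\[
\|\p_t^m\p_x^\alpha a\|_{L^2}\lessapprox\epsilon\rho^{-m}\lambda^{|\alpha|-1}\quad\text{for all }m,\alpha .
\]
By Sobolev's inequality, elements of $\cS_0$ satisfy the pointwise bounds of $\cS$. Let $\cA$ be the class of finite sums
\[
a_0+\sum_{q\ne0}a_qe^{iq\Theta},\qquad a_0\in\cS_0,\quad a_q\in\cS .
\]
We call $a_0$ the \emph{mean part}, and the rest the \emph{oscillating part}.

The sections of $\Sigma$ have area $O(N\rho^2)$, and $\epsilon/\lambda\le\epsilon N^{1/2}\rho=N^{-1-\gamma}$. So for $f\in\cA$,
\begin{equation}\label{Abd}
\|\D f\|_{L^\infty}\lessapprox\epsilon N^{|\D|},\qquad\|\D f\|_{L^2}\lessapprox N^{-1-\gamma+|\D|}.
\end{equation}
For the same reason, a product of two or more elements of $\cA$ has
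\begin{equation}\label{prod}
\text{oscillating amplitudes in }\epsilon\cS\quad\text{and mean part in }N^{-1-\gamma}\lambda\,\cS_0 .
\end{equation}
In particular, $\cA\cdot\cA\subset N^{-2\gamma}\cA$. In the rest of this section $M$ is arbitrary.

\begin{lem}\label{harm}
Let $\varphi\in\cA$ be radial, let $\Psi$ be its harmonic extension to $\{z<\bar\eta\}$, and let $y=z-\bar\eta$.
\begin{enumerate}
\item We have $\nabla_{x,z}^p\Psi|_{y=0}\in N^p\cA+\cO(M)$. Modulo $\cO(M)$, each harmonic $e^{iq\Theta}$ is mapped to the same harmonic, and $\cS_0$ is mapped to $\lambda^p\cS_0$.
\item In the coordinates $(t,x,y)$, $\|\D\p_y^p\nabla_{x,z}\Psi\|_{L^2_yL^\infty_x}\lessapprox\epsilon N^{1/2+p+|\D|}$.
\item If $\varphi=r^{-1/2}be^{iq\Theta}$ with $q\ge1$, then
\[
\bar G\varphi=r^{-1/2}\Big(q\xi b-ib_r+\frac{\bar\eta_r}{2r}\,b\Big)e^{iq\Theta}+b'e^{iq\Theta}+\cO(M),\qquad b'\in\frac{\lambda^2}{N}\cS .
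\]
\end{enumerate}
\end{lem}

\begin{proof}
For the mean part, use the Sobolev estimates for the fixed surface $\bar\eta$. They give $\|\nabla_{x,z}\Psi\|_{L^2_yH^l_x}\lessapprox\epsilon\lambda^{l-1/2}$, with similar bounds for derivatives in $t$ and $y$. This implies (1) and (2).

By conjugation, it remains to treat a harmonic with $q\ge1$. For $\Psi=r^{-1/2}\tilde\Psi$, Laplace's equation is
\[
(\p_z-i\p_r)(\p_z+i\p_r)\tilde\Psi+\frac{\tilde\Psi}{4r^2}=0 .
\]
Let $\mu=\xi/(1-i\bar\eta_r)$, so that $\operatorname{Re}\mu\sim N$. Consider functions $P(t,r,Ny)e^{q(i\Theta+\mu y)}$, where $P$ is a polynomial in $Z=Ny$ with coefficients in $r^{1/2}\cS$. The operators $\p_z+i\p_r$ and $\p_z-i\p_r$ act on $P$ as
\[
N(1-i\bar\eta_r)\p_Z+O(\lambda)\qquad\text{and}\qquad 2q\mu+N(1+i\bar\eta_r)\p_Z+O(\lambda).
\]
Here $O(\lambda)$ denotes an operator that maps such polynomials to $\lambda$ times such polynomials. The first leading part has a right inverse whose values vanish at $Z=0$. The second is invertible on polynomials.

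Start from $P=b$. Successive corrections vanishing at $Z=0$, each smaller by a factor $\lambda/N\lesssim N^{-\gamma}$, solve $(\p_z+i\p_r)\tilde\Psi=0$ to any order. For this function the Cauchy-Riemann relation gives $(\p_z-\bar\eta_r\p_r)\tilde\Psi|_{y=0}=-i\p_r(be^{iq\Theta})$, to the same order. Since $1/r\lesssim\lambda$, the term $\tilde\Psi/4r^2$ is then removed to any order by corrections of relative size $(\lambda/N)^2$.

The final error is rapidly decreasing in $Ny$. By Lemma \ref{ell}, the exact extension differs from our function by a term whose gradient is $\cO(M)$; its $y$-derivatives are estimated from the equation. The three assertions follow.
\end{proof}

\subsection{Linear case}
Let $\cY$ be the class of real radial pairs in $N^{-1}\cA\times N^{-1/2}\cA$. Let $\cZ$ be the class of real radial pairs with oscillating part in $\rho^{-1}\cY$ and mean part in $N^{-1/2}\lambda^2\cY$. Fix $\chi\in C_c^\infty(3/4,3/2)$ with $\chi=1$ near $1$.

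\begin{lem}\label{linsolve}
For each $F\in\cZ$ there is $w\in\cY$ with $\cL w-F\in N^{-\gamma}\cZ+\cO(M)$. Moreover, there is $w^0\in\cY$ with $\cL w^0\in N^{-\gamma}\cZ+\cO(M)$ which, modulo $N^{-\gamma}\cY$, equals
\begin{equation}\label{w0}
2\operatorname{Re}\big(N^{-1}\epsilon\,\chi(\nu)\,(1,i\varpi/\xi)\,e^{i\Theta}\big)\qquad\text{at }t=T .
\end{equation}
\end{lem}

\begin{proof}
We treat the harmonics separately.

\emph{The mean part.} Solve $\cL w=F$ exactly, with $w(0)=0$. We have $\|F\|_{X^l}\lessapprox N^{-1}\epsilon\lambda^{l+3/2}$. Since $\epsilon\rho$ is constant and $\lambda$ increases with $t$,
\[
\int_0^t\epsilon\lambda^p\,dt'\lessapprox\epsilon\rho\lambda^p\lesssim\epsilon\lambda^{p-3/2}\qquad(p\ge0).
\]
Lemma \ref{back} therefore gives $\|w\|_{X^l}\lessapprox N^{-1}\epsilon\lambda^l$ for $l\ge0$. Writing $w=(n,\varphi)$, the equations give
\[
\|\p_tn\|_{L^2}\lessapprox N^{-1}\epsilon\lambda^{1/2},\qquad\|\p_t\varphi\|_{L^2}\lessapprox N^{-1}\epsilon\lambda .
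\]
Integrating in time, we conclude that for all $\alpha$, including $\alpha=0$,
\[
\|\p_x^\alpha n\|_{L^2}\lessapprox N^{-1}\epsilon\lambda^{|\alpha|-1},\qquad\|\p_x^\alpha\varphi\|_{L^2}\lessapprox N^{-1}\epsilon\lambda^{|\alpha|-1/2}.
\]
By the equations, each time derivative costs at most a factor $\lambda^{3/2}+\rho^{-1}\lesssim\rho^{-1}$. Hence $w\in\cY$.

\emph{Harmonics $q\ge1$.} Write $w=r^{-1/2}(a,b)e^{iq\Theta}$, and likewise for $F$. Let $D_t=\p_t+\cV\p_r$. We use Lemma \ref{harm} and the identity $\dv(\bar{\mathbb A}\nabla n)=r^{-1}(rj^{-3}n_r)_r$. Modulo $\cO(M)$, $\cL$ acts on $(a,b)$ as $L_0+L_1+L_2$, where
\[
L_0=\begin{pmatrix}iq\varpi&-q\xi\\ j^{-3}q^2\xi^2&iq\varpi\end{pmatrix},
\]
\[
L_1\begin{pmatrix}a\\b\end{pmatrix}=
\begin{pmatrix}D_ta+\big(\cV_r+\frac{\cV}{2r}\big)a+ib_r-\frac{\bar\eta_r}{2r}b\\[1mm]
D_tb-\frac{\cV}{2r}b-iqj^{-3}(2\xi a_r+\xi_ra)-iq(j^{-3})_r\xi a\end{pmatrix}.
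\]
Measured in the class $\cY$, the operators $L_0$, $L_1$, $L_2$ have sizes $N^{3/2}$, $N^{1/2}\lambda$ and $N^{-1/2}\lambda^2$. Also $\det L_0=(q^3-q^2)\varpi^2$.

For $q\ge2$, take $(a,b)=L_0^{-1}F$. The error has size $\rho^{-1}\lambda/N$, as required.

For $q=1$, the matrix $L_0$ has right and left null vectors $\mathbf e=(1,i\varpi/\xi)$ and $\mathbf l=(i\varpi,\xi)$. We have
\[
\mathbf l\cdot L_1(a\mathbf e)=i\Big(\varpi D_ta+\xi D_t\big(\tfrac\varpi\xi a\big)-\varpi\big(\tfrac\varpi\xi a\big)_r-j^{-3}(2\xi^2a_r+\xi\xi_ra)\Big)+\dots,
\]
where the dots come from the terms of $L_1$ that contain $\cV_r$, $\cV/r$, $\bar\eta_r/r$ or $j_r$. Now use $\varpi/\xi=j^{-3/2}\xi^{1/2}$ and $D_t\xi=\varpi_r-\cV_r\xi$. After division by $2i\varpi$, the coefficient of $\varpi\xi_ra/\xi^2$ is $\frac38-\frac14-\frac12=-\frac38$. This is also the coefficient of $\varpi\xi_r/\xi^2$ in $\frac12c_r$. Hence
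\[
\mathbf l\cdot L_1(a\mathbf e)=2i\varpi\big(\cX a+\tfrac12c_ra+fa\big),
\]
where $f$ is a sum of terms $h$, $N^{1/2}h\bar\eta_{rr}$ and $N^{1/2}h\bar\eta_r/r$, with symbols $h$.

Since $\cX\nu_r=-c_r\nu_r$, the homogeneous equation is solved by $a_*=\nu_r^{1/2}e^{-f_*}$, where $\cX f_*=f$ and $f_*(T)=0$. By Lemma \ref{phase}, the function $N^{1/2}\rho\,r^{-1/2}a_*$ and its inverse satisfy the symbol bounds with $\lessapprox$. In other words, $r^{-1/2}a_*$ grows like $1/\rho$, as $\epsilon$ does. So Lemma \ref{phase}(3), applied to $a/a_*$, solves
\[
\mathbf l\cdot L_1(a\mathbf e)=\mathbf l\cdot F,\qquad a(T)=0,\qquad\text{with }r^{-1/2}a\in N^{-1}\cS .
\]
Then $F-L_1(a\mathbf e)$ is in the range of $L_0$. It equals $L_0(0,b')$, where $(0,b')$ has size $\lambda/N$ in $\cY$. The amplitude $a\mathbf e+(0,b')$ leaves an error of size $N^{-1/2}\lambda^2\lesssim N^{-\gamma}/\rho$.

Negative harmonics are obtained by conjugation. To construct $w^0$, use the same procedure with $F=0$, taking for $a$ the product of $a_*$ and the function of $\nu$ that gives \eqref{w0}.
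\end{proof}

\subsection{Nonlinear case}
Let $\bar\phi$ be the flattened potential of $\bar U$.

\begin{prop}\label{app}
For every $M\ge5$ and all large $N$ there is an axisymmetric $U_a\in C^\infty([0,T];H^\infty\times H^\infty)$, with flattened potential $\phi_a$, such that
\begin{gather}
\p_tU_a-\cF(U_a)\in\cO(M),\label{res}\\
U_a-\bar U\in w^0+N^{-\gamma}\cY+\cO(M),\label{shape}\\
\|\D\nabla_{x,z}(\phi_a-\bar\phi)\|_{L^2_zL^\infty_x}\lessapprox\epsilon N^{|\D|}\quad\text{for all }\D.\label{int}
\end{gather}
\end{prop}

\begin{proof}
\emph{Step 1. The ansatz.} Given $w=(n,\varphi)\in\cY$, let $\Psi$ be the harmonic extension of $\varphi$ to $\{z<\bar\eta\}$, and let $\Phi=\bar\Phi+\Psi$. Continue $\Phi$ smoothly across the surface by Seeley's extension operator \cite{S} in the variable $y=z-\bar\eta$. Define
\[
\eta=\bar\eta+n,\qquad\psi=\Phi|_{z=\eta},\qquad U(w)=(\eta,\psi).
\]
The function $\Delta_{x,z}\Phi$ vanishes for $y\le0$, and $N|n|\lessapprox N^{-2\gamma}$. By Taylor's formula, it is therefore $\cO(M)$ for every $M$ in the layer between the two surfaces. By Lemma \ref{ell}, $\Phi(t,x,z+\eta)$ differs from the flattened potential of $U(w)$ by a function whose gradient is $\cO(M)$. Lemma \ref{harm}(2), \eqref{Abd} and the chain rule now give \eqref{int} for $U(w)$.

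\emph{Step 2. Conservation form.} For a vector field $\mathbf w$, write $\mathbf w\langle\eta\rangle=(w_3-\nabla\eta\cdot\mathbf w_x)|_{z=\eta}$. Then
\[
\mathbf w\langle\eta\rangle=\mathbf w\langle\bar\eta\rangle-\dv\int_{\bar\eta}^\eta\mathbf w_x\,dz+\int_{\bar\eta}^\eta\dv_{x,z}\mathbf w\,dz .
\]
Let $\mathbf R(\Phi)=\frac12|\nabla_{x,z}\Phi|^2e_3-\Phi_z\nabla_{x,z}\Phi$, whose divergence is $-\Phi_z\Delta_{x,z}\Phi$. For harmonic $\Phi$, the right side of \eqref{WW} is
\[
\cF_1=(\nabla_{x,z}\Phi)\langle\eta\rangle,\qquad\cF_2=\kappa(\eta)-g\eta-\mathbf R(\Phi)\langle\eta\rangle .
\]
Hence, modulo $\cO(M)$, the components of $\p_tU(w)-\cF(U(w))$ are
\begin{align*}
P_1&=\p_t\eta-(\nabla_{x,z}\Phi)\langle\bar\eta\rangle+\dv\int_{\bar\eta}^\eta\nabla\Phi\,dz,\\
P_2&=\p_t(\Phi|_{z=\eta})+g\eta-\kappa(\eta)+\mathbf R(\Phi)\langle\bar\eta\rangle+\dv\int_{\bar\eta}^\eta\Phi_z\nabla\Phi\,dz .
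\end{align*}

Expand these expressions in powers of $w$ by Taylor's formula. We stop at a degree, depending only on $M$ and $\gamma$, for which the remainder is $\cO(M)$. The constant term vanishes. The linear term is the linearization of \eqref{WW} in the direction $(n,\varphi+\bar Bn)$. By \eqref{lin}, it equals $\Gamma\cL w$, where $\Gamma(F_1,F_2)=(F_1,F_2+\bar BF_1)$. Note that $\Gamma^{\pm1}$ preserves $\cZ$.

The remaining terms have the form
\begin{equation}\label{Qform}
Q(w)=\Big(N^{-1/2}\dv\Pi,\ \ N^{-1/2}\p_t\Pi+\dv\Pi+\mathbf R(\Psi)\langle\bar\eta\rangle\Big).
\end{equation}
Each $\Pi$ stands for a sum of products of at least two of the quantities
\[
Nn,\qquad\nabla n,\qquad N^{1/2-p}\nabla^p_{x,z}\Psi|_{y=0}\quad(p\ge1),
\]
with coefficients whose derivatives are all bounded. These quantities lie in $\cA+\cO(M)$.

\emph{Step 3. The nonlinear terms.} We claim that $Q(w)\in N^{-\gamma}\cZ+\cO(M)$. By \eqref{prod}, the oscillating part lies in $N^{3/2}\epsilon\cY=N^{-\gamma}\rho^{-1}\cY$.

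On the mean part of $\Pi$, the operators $\dv$ and $N^{-1/2}\p_t$ cost only a factor $\lambda$. By \eqref{prod}, the terms containing $\Pi$ thus have mean part in $N^{-\gamma}N^{-1/2}\lambda^2\cY$. For the last term we use the formula
\[
\mathbf R(\Psi)\langle\bar\eta\rangle=\frac{\varphi_r^2-(\bar G\varphi)^2-2\bar\eta_r\,\varphi_r\,\bar G\varphi}{2j^2}.
\]
On the $q$-th harmonic, $\p_r$ and $\bar G$ act as $iq\xi$ and $|q|\xi$, with relative error $\lambda/N$. When the associated symmetric bilinear form is evaluated on the harmonics $q$ and $-q$, the leading contributions of the first two terms cancel. The two leading contributions of the third term also cancel. So this pair produces $\lambda$, rather than $N$, times a product as in \eqref{prod}. Two mean parts produce $\lambda^2/N\lesssim\lambda$ times such a product. The claim follows.

All these estimates are multilinear. Hence, for $w\in\cY$ and $w'\in N^{-p\gamma}\cY$ with $p\ge0$,
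\[
Q(w+w')-Q(w)\in N^{-(p+1)\gamma}\cZ+\cO(M).
\]

\emph{Step 4. Iteration.} For $w=w^0$ we have $\cL w+\Gamma^{-1}Q(w)\in N^{-\gamma}\cZ+\cO(M)$. Suppose that this residual lies in $N^{-p\gamma}\cZ+\cO(M)$. Lemma \ref{linsolve} provides a correction $w'\in N^{-p\gamma}\cY$ for which the residual of $w+w'$ lies in $N^{-(p+1)\gamma}\cZ+\cO(M)$. After finitely many steps the residual is $\cO(M)$, and we set $U_a=U(w)$. Finally, \eqref{shape} holds because $w\in w^0+N^{-\gamma}\cY$ and $\psi-\bar\psi=\varphi+\bar Bn+N^{-1/2}\Pi+\cO(M)$.
\end{proof}

\section{Proof of Theorem \ref{FT}}

The main step is the stability of $U_a$.

\begin{prop}\label{stab}
Let $k\ge10$ be an integer and let $s=3k/2$. Let $M$ be large in terms of $k$, and then let $N$ be large. The solution $U$ of \eqref{WW} with $U(0)=U_a(0)$ is regular on $[0,T]$, and $[U-U_a]_{X,s}\le N^{-M/2}$ on $[0,T]$.
\end{prop}

\begin{proof}
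Put $W=U-U_a$ and
\[
\cM=[W]_{X,s},\qquad\theta=N^{\gamma/2}\epsilon,\qquad\fm=1+N^{3/2}\theta .
\]
Then $N^{-2}\lesssim\theta\le N^{-\gamma}$, and
\begin{equation}\label{intm}
\int_0^T\fm\,dt\lesssim1+N^{-\gamma/2}\log N\lesssim1 .
\end{equation}
Below, $C$ depends only on $k$, and $\cM_*=\cM+N^{C-M}$. We work on an interval $[0,T']$ on which $U$ exists and $\cM\le N^{-M/2}$.

\emph{Step 1. Two expansions.} Let $\cG$ be a smooth function and let $l\in\{s-\frac12,s\}$. Consider vector valued functions $\bar Y$, $Y_a$ and $Y=Y_a+y$. Assume that $\bar Y$ has bounded derivatives, that $|\D(Y_a-\bar Y)|\lesssim\theta N^{|\D|}$, and that $[y]_l\lesssim N^{-M/4}$. Then
\begin{gather}
\big[\cG(Y)-\cG(Y_a)-\cG'(\bar Y)y\big]_l\lesssim\theta\,[y]_l,\label{E1}\\
\big\|\p_t^k\big(\cG(Y)-\cG(Y_a)\big)-\cG'(Y)\p_t^ky\big\|_{l-s+3/2}\lesssim\fm N^{s-3/2}[y]_l .\label{E2}
\end{gather}

For \eqref{E1}, the term $(\cG'(Y_a)-\cG'(\bar Y))y$ is estimated by Leibniz' rule. The rest is quadratic in $y$, and is $O(N^C[y]_l^2)$ by the Sobolev product estimates.

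For \eqref{E2}, expand by the chain rule. Each remaining term contains a factor $\p_t^my$ with $m\le k-1$; we choose one with $m$ maximal. Its norm is at most $N^{3m/2}[y]_l$. The other factors carry $k-m\ge1$ time derivatives. A factor $\p_t^pY_a$ with $p\ge1$ is $O(\fm N^{3(p-1)/2})$, and each $x$-derivative of it costs a factor $N$. A further factor $\p_t^py$ has $p\le k/2$, and obeys the same bound, with two $x$-derivatives, by Sobolev's inequality. Since $\fm\lesssim N^{3/2}$, this proves \eqref{E2}.

The same proof applies on $\R^3_-$ to
\[
Y=(\nabla\eta,\nabla_{x,z}\phi),\qquad\cG(Y)=A(\nabla\eta)\nabla_{x,z}\phi .
\]
Indeed, every term contains exactly one factor that depends on $z$. We measure it in $L^2_z$, using \eqref{int}. Because $\cG$ is linear in its second argument, \eqref{E1} requires smallness only of the first component of $y$.

\emph{Step 2. The equations for $W$.} Let $u=\phi-\phi_a$. By \eqref{E1}, the field
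\[
\cG(Y)-\cG(Y_a)=\bar A\nabla_{x,z}u+A'(\nabla\bar\eta)[\nabla W_1]\nabla_{x,z}\bar\phi+\mathbf f
\]
has $[\mathbf f]_s\lesssim\theta(\cM+[\nabla_{x,z}u]_s)$. It is divergence free, and $u|_{z=0}=W_2$. Lemma \ref{ell} gives
\begin{equation}\label{F1}
[\nabla_{x,z}u]_s+N^{-1/2}[\cF_1(U)-\cF_1(U_a)]_{s-1/2}\lesssim\cM .
\end{equation}
The same boundary value problem with $\mathbf f=0$ defines $\cF_1'(\bar U)W$. Subtracting it, and using Lemma \ref{ell} again,
\[
[\cF_1(U)-\cF_1(U_a)-\cF_1'(\bar U)W]_{s-1/2}\lesssim N^{1/2}\theta\cM .
\]
In the same way, \eqref{E2} and Lemma \ref{ell}, with the surface $\eta$ and $l=3/2$, give
\[
\|\p_t^k(\cF_1(U)-\cF_1(U_a))-\cF_1'(U)\p_t^kW\|_1\lesssim\fm N^{s-1}\cM .
\]

For the second component, write $\cF_2=-g\eta+\dv\cG_1(\nabla\eta)+N\cG_2(Y)$, where now
\[
Y=\big(\nabla\eta,\ N^{-1/2}\nabla\psi,\ N^{-1/2}G(\eta)\psi\big).
\]
The functions $\cG_1$ and $\cG_2$ are smooth and independent of $N$. By \eqref{F1}, $[Y-Y_a]_{s-1/2}\lesssim\cM$. The hypothesis on $Y_a$ follows from \eqref{Abd}, \eqref{res} and \eqref{shape}. We apply Step 1 to $\cG_1$ with $l=s$, and to $\cG_2$ with $l=s-\frac12$. The errors already found for $\cF_1$ enter multiplied by $\bar B$ or $B$, which are $O(N^{1/2})$.

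Together with \eqref{res}, this yields two forms of the equation for $W$:
\begin{gather}
\p_tW=\cF'(\bar U)W+R,\qquad[R]_{X,s-3/2}\lesssim N^{3/2}\theta\cM+N^{C-M},\label{low}\\
\p_t^{k+1}W=\cF'(U)\p_t^kW+R',\qquad N\|R_1'\|_1+N^{1/2}\|R_2'\|_{1/2}\lesssim\fm N^s\cM_* .\label{top}
\end{gather}
We also obtain $[\cF_2(U)-\cF_2(U_a)]_{s-1}\lesssim N\cM$. With \eqref{F1} and the equation differentiated $k-1$ times, this gives
\begin{equation}\label{crude}
N\|\p_t^kW_1\|_1+N^{1/2}\|\p_t^kW_2\|_{1/2}\lesssim N^s\cM_* .
\end{equation}

\emph{Step 3. Ellipticity.} Differentiate \eqref{low} $m$ times in $t$, where $m<k$, and apply \eqref{ellF}. This gives
\[
\|\p_t^mW\|_{X^{s-3m/2}}\lesssim\|\p_t^{m+1}W\|_{X^{s-3(m+1)/2}}+(\theta+N^{-1/2})N^s\cM+N^{C-M}.
\]
Iterating bounds $\|W\|_{X^s}$ by $\|\p_t^kW\|_X$ and the same errors. Then \eqref{low} bounds the time derivatives of $W$ successively in terms of $\|W\|_X+N^{-s}\|W\|_{X^s}$. After absorbing the terms that are $o(1)\cM$,
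\begin{equation}\label{equiv}
\cM\lesssim\|W\|_X+N^{-s}\|\p_t^kW\|_X+N^{C-M}.
\end{equation}

\emph{Step 4. Energy estimates.} Since $W(0)=0$, Lemma \ref{back} and \eqref{low} give
\begin{equation}\label{lowE}
\|W(t)\|_X\lesssim\int_0^t\fm\cM_*\,dt'.
\end{equation}
Next let $n=\p_t^kW_1$ and $\varphi=\p_t^kW_2-Bn$, and let $e$ be their energy, as in Lemma \ref{energy}. By \eqref{VB}, \eqref{Abd}, \eqref{shape} and the smallness of $\cM$, the slope of $\eta$ is bounded, and for $|\alpha|\le1$
\[
|\p_x^\alpha v|\lesssim(1+N^{1/2}\theta)N^{|\alpha|},\qquad|\p_x^\alpha\nabla v|\lesssim\fm N^{|\alpha|},\qquad|\p_x^\alpha\fa|\lesssim\fm N^{1/2+|\alpha|}.
\]
Hence \eqref{top} and \eqref{crude} give
\[
\|\nabla^2V\|_{L^\infty}\|n\|_{L^2}+\|R_1'\|_{H^1}+\|R_2'-BR_1'-\fa n\|_{H^{1/2}}\lesssim\fm N^s\cM_* .
\]
They also give $\|Bn\|_{H^{1/2}}+\|\p_t^kW\|_{L^2}\lesssim(\theta+N^{-1/2})N^s\cM_*$. It follows that
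\[
e^{1/2}\lesssim N^s\cM_*,\qquad\|\p_t^kW\|_X\lesssim e^{1/2}+o(1)N^s\cM_* .
\]
Lemma \ref{energy} now yields $e(t)^{1/2}\lesssim N^s\big(\cM_*(0)+\int_0^t\fm\cM_*\big)$. Combining this with \eqref{equiv} and \eqref{lowE},
\[
\cM_*(t)\lesssim\cM_*(0)+\int_0^t\fm\cM_*\,dt'.
\]
By \eqref{intm} and Gronwall's lemma, $\cM_*(t)\lesssim\cM_*(0)$.

\emph{Step 5. Conclusion.} The bounds of Step 2 for $\p_t^m(\cF(U)-\cF(U_a))$ involve only the derivatives $\p_t^pW$ with $p\le m$. Since $W(0)=0$, induction on $m$ and \eqref{res} give $\cM(0)\lesssim N^{C-M}$. Thus $\cM\lesssim N^{C-M}$ on $[0,T']$. If $M>2C$ and $N$ is large, this improves our assumption. A continuity argument and Theorem \ref{LWP} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{FT}]
Take $\gamma=\delta/10$ and $k\ge10+2/\delta$. Choose $M$ large, and let $U$ be given by Proposition \ref{stab}. We show that (a), (b) and (c) hold for large $N$. The difference $U-U_a$ and the terms $\cO(M)$ tend to zero, as fast as needed, in all the norms involved.

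By \eqref{shape}, \eqref{Abd} and \eqref{VB},
\[
\|U-\bar U\|_{X^1}\lessapprox N^{-\gamma},\qquad\|\eta-\bar\eta\|_{C^1}\lessapprox N^{-2\gamma},
\]
and $\|\nabla^p(v-\bar v)\|_{L^2}\lessapprox N^{p-1/2-\gamma}$ for $p=0,1$. The radial inequality $r|f(r)|^2\lesssim\|f\|_{L^2}\|\nabla f\|_{L^2}$ gives $r^{1/2}|v-\bar v|\lessapprox N^{-\gamma}$. This proves (a).

For $t\le T-\delta$ we have $\rho\sim\lambda\sim1$. By \eqref{Abd}, the quantity in Theorem \ref{MT}(1) is $\lessapprox N^{3/2}\epsilon\lesssim N^{-\gamma}$. At these times the oscillating part of $U_a-\bar U$ is supported in $\{r\gtrsim N^{1/2}\}$. All derivatives of the mean part tend to zero uniformly. This proves (b).

At $t=T$ we have $\epsilon=N^{-2\gamma}$, and \eqref{w0} and \eqref{shape} give
\begin{align*}
\eta_r-\bar\eta_r&=-2N^{-2\gamma}\big(N^{-1}\xi\,\chi(\nu)\sin\Theta+o(1)\big),\\
\psi_r-\bar\psi_r&=-2N^{1/2-2\gamma}\big(N^{-3/2}\varpi\,\chi(\nu)\cos\Theta+o(1)\big).
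\end{align*}
By Lemma \ref{phase}, $\chi(\nu)=1$ on an annulus whose radius and width are both comparable to $N^{-1+\gamma}$. Across this annulus $\Theta_r\sim N$, so $\Theta$ runs through about $N^\gamma$ periods. Let $\varrho\sim N^{-1+\gamma}$ be its outer radius. We have $|\bar\eta_r|+|\bar\psi_r|\lesssim\varrho$ for $r\le\varrho$. Therefore the mean values in (c) are $\gtrsim N^{-2\gamma}$ and $\gtrsim N^{1/2-2\gamma}$, respectively. Since $\delta=10\gamma$, this proves (c).
\end{proof}

\section{Proof of the Main Theorem \ref{MT}}

Let $U^0=\bar U$. For $\ell\ge1$, let $U^\ell$ be given by Theorem \ref{FT}, with $U^{\ell-1}$ in place of $\bar U$ and with a parameter
\[
\delta_\ell\le2^{-\ell}\min(\delta,T,1/2).
\]
Let $\varrho_\ell$ be the corresponding radius. The inequalities in (c) are strict, and the mean values in them are continuous on $X^1$. So we can choose each $\delta_\ell$ so small that the inequalities obtained at step $\ell$ hold for $U^m$ for all $m\ge\ell$.

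By (a), the sequence $U^\ell$ converges in $C([0,T];X^1)$ to a limit $U$, and $\eta^\ell$ converges in $C([0,T];C^1)$. The velocities $v^\ell$ converge uniformly on $[0,T]\times\{|x|\ge R\}$ for every $R>0$. By (b), $U^\ell$ converges in $C^\infty_{\rm loc}([0,T)\times\R^2)$. It also converges in the norms of Theorem \ref{MT}(1), uniformly on $[0,T']$ for each $T'<T$.

The map $(\eta,\psi)\mapsto G(\eta)\psi$ is continuous from $C^1\times H^{1/2}$ to $H^{-1/2}$, by the variational definition of $G$. Hence $U$ solves \eqref{WW} pointwise for $t<T$, and its energy is the limit of the constant energies of the $U^\ell$. Summing the bounds in (a) and (b) gives assertions (1) and (2) of the theorem.

It remains to prove (3). For every $\ell$,
\begin{equation}\label{final}
\frac1{\pi\varrho_\ell^2}\int_{|x|\le\varrho_\ell}|\nabla\eta(T)|\ge\varrho_\ell^{\delta_\ell},\qquad
\frac1{\pi\varrho_\ell^2}\int_{|x|\le\varrho_\ell}|\nabla\psi(T)|\ge\varrho_\ell^{-1/2+\delta_\ell},
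\end{equation}
and $\varrho_\ell,\delta_\ell\to0$. The slope of $\eta$ is bounded, so $|\nabla\psi|\lesssim|v|$ by \eqref{VB}. Since $U$ is continuous in time with values in $X^1$, for each $R>0$ and all large $\ell$ we get
\[
\liminf_{t\uparrow T}\ \sup_{|x|\le R}|v(t,x)|\gtrsim\varrho_\ell^{-1/2+\delta_\ell}.
\]
The right side tends to infinity with $\ell$. Next, for a radial surface,
\[
\frac{\eta_r}{\sqrt{1+\eta_r^2}}=\frac1r\int_0^r\kappa(\eta)\,r'\,dr' .
\]
So the first inequality in \eqref{final} gives, in the same way,
\[
\liminf_{t\uparrow T}\ \sup_{|x|\le R}|\kappa(\eta)(t,x)|\gtrsim\varrho_\ell^{-1+\delta_\ell}\to\infty .
\]
By H\"older's inequality, $\|v(T)\|_{L^p(|x|\le\varrho_\ell)}\gtrsim\varrho_\ell^{2/p-1/2+\delta_\ell}$, which tends to infinity when $p>4$. Finally, $\nabla\eta(T,0)=0$ by symmetry. If $\eta(T)$ were of class $C^{1,\beta}$ near the origin, then $|\nabla\eta(T,x)|\lesssim|x|^\beta$, contradicting \eqref{final} for large $\ell$. \qed

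\end{document}
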